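\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\ep{\epsilon}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\pa{\partial}
\def\les{\lesssim}
\def\Lb{\underline{L}}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^{n-1}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}
\def\bV{\mathbf{V}}
\newcommand{\nabb}{\mbox{$\nabla \mkern-13mu /$\,}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{Modified scattering for large solutions of defocusing wave equations\\ with the critical long range power}
\author{Claude}
\date{Autonomous unpublished manuscript}
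\maketitle

\begin{abstract}
We find the asymptotics, along almost every null direction, of solutions to the quadratic defocusing wave equation in $\R^{1+3}$ and the cubic one in $\R^{1+2}$. The data are compactly supported, of arbitrary size and without symmetry. The radiation field is replaced by a unique solution of the one dimensional nonlinear wave equation with null coordinates $\frac{t-|x|}{2}$ and $\log\frac{t+|x|}{2}$, and the error gains almost a full power of $t$. The convergence also holds in the energy norm with an arbitrarily small loss of angular integrability, and without loss for radial data.
\end{abstract}

\section{Introduction}
This paper describes the large time behavior of real solutions to
\begin{equation}\label{eq:NLW}
\Box\phi=(-\pa_t^2+\Delta)\phi=|\phi|^{p-1}\phi,\qquad (\phi,\pa_t\phi)|_{t=t_0}=(\phi_0,\phi_1)
\end{equation}
in $\R^{1+n}$ for $(n,p)=(3,2)$ and $(n,p)=(2,3)$. In both cases $p=\frac{n+1}{n-1}$. For this power the potential $|\phi|^{p-1}$ generated by a free wave decays like $t^{-1}$ and just fails to be integrable in time.

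Throughout, the data belong to $H^3\times H^2$ and are supported in $\{|x|\le R\}$. We normalize the initial time to be $t_0=R+4$. The conserved energy is
\[
E=\int_{\R^n}\frac12|\pa\phi|^2+\frac{|\phi|^{p+1}}{p+1}\,dx,\qquad \pa=(\pa_t,\nabla).
\]
Write $x=r\om$ with $\om\in\Sp$, and set
\[
u=\frac{t-r}{2},\qquad v=\frac{t+r}{2},\qquad s=\log v.
\]
The asymptotic dynamics will be given by the defocusing wave equation in $\R^{1+1}$,
\begin{equation}\label{eq:1D}
\pa_u\pa_s\Psi+|\Psi|^{p-1}\Psi=0.
\end{equation}
Fix a number $\theta$ and define the wave zones $\cZ_S$ by
\begin{equation}\label{eq:theta}
\frac{4}{(p+1)^2}<\theta<\frac12,\qquad \cZ_S=\{(u,s):\ s\ge S,\ 0\le u\le s^\theta\}.
\end{equation}
By a \emph{profile} we mean a continuous distributional solution of \eqref{eq:1D} on some $\cZ_S$ which vanishes for $u\le2$.

\begin{Thm}\label{thm:main}
Let $\phi$ solve \eqref{eq:NLW} with data as above. For almost every $\om\in\Sp$ there is a profile $\Psi_\om$, defined on some $\cZ_{S(\om)}$, such that for all $\ep>0$
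\begin{equation}\label{eq:main}
\big|\phi(t,r\om)-r^{-\frac{n-1}{2}}\Psi_\om(u,s)\big|\le C_{\om,\ep}\,t^{-\frac{n+1}{2}+\ep},\qquad (u,s)\in\cZ_{S(\om)}.
\end{equation}
Any two such profiles agree on their common domain. Moreover, for these $\om$ and every $U>0$,
\begin{equation}\label{eq:log}
|\phi(t,r\om)|\le C_{\om,U}\,t^{-\frac{n-1}{2}}(\log t)^{-\frac{1}{p+3}},\qquad u\le U,\quad t\ge t_0.
\end{equation}
\end{Thm}

The second theorem compares the solution with its profile on the whole of $\R^n$. Define
\[
\bV(t,r\om)=\tfrac12 r^{-\frac{n-1}{2}}\pa_u\Psi_\om(u,s)\,(1,-\om)\quad\text{if }(u,s)\in\cZ_{S(\om)},\qquad \bV=0\quad\text{otherwise}.
\]

\begin{Thm}\label{thm:energy}
For a suitable choice of $S(\om)$ the following statements hold.
\begin{itemize}
\item[(i)] The energy of $\phi$ at time $t$ in the region $\{u\ge s^\theta\}$ is $O((\log t)^{-\delta})$ for some $\delta>0$.
\item[(ii)] For every $1\le\alpha<2$,
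\[
\lim_{t\to\infty}\int_{\Sp}\Big(\int_0^\infty|\pa\phi-\bV|^2(t,r\om)\,r^{n-1}dr\Big)^{\frac\alpha2}d\om=0.
\]
Also $\pa\phi-\bV\to0$ in $L^2(\{x:x/|x|\in G\})$ for sets $G\subset\Sp$ whose complements have arbitrarily small measure.
\item[(iii)] The limit $\cE(\om)=\lim_{s\to\infty}\frac12\int_0^{s^\theta}|\pa_u\Psi_\om|^2du$ exists for almost every $\om$, and
\[
\lim_{t\to\infty}\frac12\|\pa\phi(t)-\bV(t)\|_{L^2(\R^n)}^2=E-\int_{\Sp}\cE(\om)\,d\om=:E_{\rm def}.
\]
\item[(iv)] For radial data $E_{\rm def}=0$. Along any sequence of data converging in $H^3\times H^2$ to radial data, $E_{\rm def}\to0$. For the data $\lambda(\phi_0,\phi_1)$ with $\phi_0,\phi_1\in C_c^\infty$, $E_{\rm def}=o(\lambda^2)$ as $\lambda\to0$.
\end{itemize}
\end{Thm}

\begin{Remark}
For a free wave, \eqref{eq:main} holds for bounded $u$ with $\ep=0$ and with $\Psi_\om$ independent of $s$. So the error is the linear one up to a factor $t^\ep$. By \eqref{eq:log} the solution itself decays logarithmically faster than a free wave. The proof shows that the power $t^{-\frac{n-1}{2}}$ in \eqref{eq:log} cannot be improved unless $\Psi_\om$ vanishes for $u\le U$.
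\end{Remark}

\begin{Remark}
The constants in Theorem \ref{thm:main} are not uniform in $\om$. For general non-radial data we do not exclude that energy concentrates on a null set of directions. The number $E_{\rm def}$ is the amount which does so, and we have no information on it beyond (iii) and (iv).
\end{Remark}

Global existence for energy subcritical powers is classical, see Ginibre--Velo \cite{GV}. In $\R^{1+3}$, scattering of localized solutions to free waves in the energy space was proved by Strauss \cite{Strauss} for $3\le p<5$. The lower bound was reduced to $p>2.7005$ by Pecher \cite{Pecher} and to $p>2.3542$ by Yang \cite{Yang:decay}. In $\R^{1+2}$, Wei and Yang \cite{WY2} reached $p>2\sqrt5-1$.

For the long range powers $p\le\frac{n+1}{n-1}$ the known decay results are upper bounds. Yang \cite{Yang:bound}, whose paper is our starting point, proved that solutions in $\R^{1+3}$ are bounded when $\frac32<p\le2$. Wei and Yang then obtained the rate $t^{-\frac13+\ep}(1+|u|)^{-\frac13+\ep}$ for $(n,p)=(3,2)$ in \cite{WY3} and the rate $t^{-\frac14+\ep}$ for $(n,p)=(2,3)$ in \cite{WY2}. These bounds are uniform in $\om$ and need no compact support, but they do not identify a leading term. The precise asymptotics for small powers is recorded as unknown in \cite{WY3}. Theorem \ref{thm:main} addresses this question at the critical power. We know of no earlier result of this type for \eqref{eq:NLW}, even for small data.

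Equation \eqref{eq:1D} is the asymptotic equation of \eqref{eq:NLW} in the sense of H\"ormander \cite{Hormander}. Such equations have been justified for small solutions of several wave equations with derivatives in the nonlinearity, see Katayama--Murotani--Sunagawa \cite{KMS}, Deng--Pusateri \cite{DP} and Yu \cite{Yu}. There the angular Laplacian can be neglected because smallness gives control of angular derivatives. For large solutions of \eqref{eq:NLW} no such control was available, and the pointwise bounds above are far too weak to supply it. A second difficulty is that \eqref{eq:1D} is not an ordinary differential equation in $s$. Its solutions decay, by the work of Lindblad--Tao \cite{LT} and Wei--Yang \cite{WY1}, and their energy can drift to $u=\infty$. The zone in which we compare $\phi$ and $\Psi$ must therefore widen with time.

Our main new estimate concerns the half spaces $\{t-x\cdot\om_0\le U\}$, which are the pasts of points at null infinity. They replace the backward light cones of \cite{Yang:bound}. On averaging over $\om_0$, the ordinary energy flux shows that in most of these half spaces the potential $|\phi|^{p-1}$, suitably rescaled, has spacetime $L^n$ norm at most about $U$. A weighted energy estimate in which the \emph{retarded} time is the evolution variable then bounds two angular derivatives, with a loss $t^\ep\exp(CU^{2+\ep})$. This loss is harmless as long as $U\les(\log t)^\theta$ with $\theta<\frac12$.

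To see that such a zone contains the energy, we transplant the multipliers of Wei--Yang \cite{WY1} from $\R^{1+1}$ to $\R^{1+n}$. This works for $\theta>4/(p+1)^2$, and the two conditions on $\theta$ are compatible for $p=2,3$. The use of null hyperplanes, and the family of vector fields to which the multiplier of Lemma \ref{lem:energy} belongs, come from \cite{WY2,WY3}. These vector fields are planar analogues of the $r$-weighted multipliers of Dafermos--Rodnianski \cite{DR}.

\section{Preliminaries and notations}
Let $f(y)=|y|^{p-1}y$, $F(y)=\frac{1}{p+1}|y|^{p+1}$ and $T_{00}=\frac12|\pa\phi|^2+F(\phi)$. We write $L=\pa_t+\pa_r$, $\Lb=\pa_t-\pa_r$, $\nabb$ for the angular part of $\nabla$, and $\Delta_\om$ for the Laplacian on $\Sp$. The identities
\[
\tfrac{n-1}{2}\,p=\tfrac{n+1}{2},\qquad \tfrac{n-1}{2}(p+1)=n,\qquad n(p-1)=p+1
\]
will be used freely. Let $\cN=\|(\phi_0,\phi_1)\|_{H^3\times H^2}$ and fix $M\ge\cN$. Implicit constants in $\les$ depend only on $R$, $M$, $\theta$ and on the exponents appearing in the statement concerned.

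The global finite energy solution satisfies
\[
\|f(\phi)\|_{H^1}\les\|\phi\|_{H^1}^{p-1}\|\phi\|_{H^2},\qquad \|f(\phi)\|_{H^2}\les\|\phi\|_{H^2}^p.
\]
Hence $(\phi,\pa_t\phi)\in C([t_0,\infty);H^3\times H^2)$, with norm $O(\cN)$ on bounded time intervals. In particular $\phi\in C^1\cap H^2_{\rm loc}$ in spacetime, which justifies the multiplier identities for $\phi$ below. The solution is supported in $\{t-r\ge4\}$.

By the energy identity, the energy inside an outgoing cone $\{t-r=c\}$ is nondecreasing in time, and the flux of $F(\phi)$ through this cone is at most $E$. Integration in $c$ gives
\begin{equation}\label{eq:flux}
\iint_{t\ge t_0,\ t-r\le U}F(\phi)\,dxdt\le UE.
\end{equation}

To avoid initial boundary terms, take a smooth function $0\le\zeta_0(t)\le1$ which is $0$ for $t\le t_0$ and $1$ for $t\ge t_0+1$. Then $\varphi=\zeta_0\phi$ satisfies, on all of $\R^{1+n}$,
\begin{equation}\label{eq:cut}
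\Box\varphi=f(\varphi)+g,\qquad \sup_t\|g(t)\|_{H^2}\les\cN,
\end{equation}
where $g$ is supported in $\{t_0\le t\le t_0+1,\ t-r\ge4\}$.

Given $\om_0\in\Sp$, let $y\in\R^{n-1}$ be the component of $x$ orthogonal to $\om_0$, and put
\[
\eta=t+x\cdot\om_0,\qquad \ell=t-x\cdot\om_0.
\]
On $\{\eta>0\}$ we use the coordinates
\[
\xi=\frac{t^2-r^2}{4\eta}=\frac14\Big(\ell-\frac{|y|^2}{\eta}\Big),\qquad \si=\log\eta,\qquad z=\frac y\eta.
\]
We have $\Box=-4\pa_\ell\pa_\eta+\Delta_y$ and
\[
\pa_\ell=\tfrac14\pa_\xi,\qquad \eta\pa_\eta=\pa_\si-z\cdot\nabla_z+\tfrac14\eta|z|^2\pa_\xi,\qquad \nabla_y=\eta^{-1}\nabla_z-\tfrac12z\pa_\xi .
\]
Therefore $\eta\Box=-\pa_\xi(\pa_\si+\frac{n-1}{2})+e^{-\si}\Delta_z$, and
\begin{equation}\label{eq:box}
\eta^{\frac{n+1}{2}}\Box w=(-\pa_\xi\pa_\si+e^{-\si}\Delta_z)(\eta^{\frac{n-1}{2}}w),\qquad \pa_\xi=2(\pa_t-\om_0\cdot\nabla),\qquad dxdt=2\eta^n\,d\xi d\si dz.
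\end{equation}
On $\{t-r\ge4\}$ we have $\eta\ge4$, $\si>1$, $\xi\ge1$ and $t\le\xi\eta$.

\section{A weighted energy estimate through null hyperplanes}
This section shows that the energy stays in the wave zone. By \eqref{eq:theta} we can fix $0<\nu<\mu<1$ with
\begin{equation}\label{eq:munu}
\frac\nu\mu(1-\mu)>\frac{4}{(p+1)^2},\qquad \delta:=\mu\theta-\nu>0.
\end{equation}
Indeed, first choose the ratio $\nu/\mu$ between $4/(p+1)^2$ and $\theta$, and then take $\mu$ small.

\begin{Prop}\label{prop:loc}
The solution satisfies
\begin{gather}
\iint_{t\ge t_0}\frac{u^\mu}{(\log t)^\nu}\Big(\frac{|\pa\phi|^2}{t\log t}+\frac{F(\phi)}{u}\Big)dxdt\les\cN^2,\label{eq:bulk}\\
\int_{u\ge U}T_{00}(t,x)\,dx\les U^{-\mu}(\log t)^\nu\cN^2,\qquad U>0,\quad t\ge t_0,\label{eq:interior}\\
\lim_{t\to\infty}\int_{\R^n}|L\phi|^2+|\nabb\phi|^2+F(\phi)+t^{-2}\phi^2\,dx=0.\label{eq:good}
\end{gather}
\end{Prop}

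\begin{proof}
Fix $\om_0$. By \eqref{eq:cut} and \eqref{eq:box}, the function $\Phi=\eta^{\frac{n-1}{2}}\varphi$ solves
\[
\Phi_{\xi\si}-e^{-\si}\Delta_z\Phi+f(\Phi)=-\eta^{\frac{n+1}{2}}g.
\]
Following \cite{WY1}, we multiply by $X\Phi=a\Phi_\xi+b\Phi_\si+\chi\Phi$, where
\[
a=\xi^\mu\si^{-\nu},\qquad b=\si a_\xi,\qquad \chi=\frac{2}{p+1}a_\xi.
\]
Put $N=\frac12e^{-\si}|\nabla_z\Phi|^2$ and $F=F(\Phi)$. Up to divergences in $z$, the products of the left hand side of the equation with $\Phi_\xi$, $\Phi_\si$ and $\Phi$ are respectively
\[
\tfrac12\pa_\si\Phi_\xi^2+\pa_\xi(N+F),\qquad \tfrac12\pa_\xi\Phi_\si^2+\pa_\si(N+F)+N,\qquad \pa_\xi(\Phi\Phi_\si)-\Phi_\xi\Phi_\si+2N+(p+1)F.
\]
Since $a_\xi+b_\si=(2-\nu)a_\xi$, we obtain
\begin{equation}\label{eq:id}
\pa_\si A+\pa_\xi B-\dv_z(e^{-\si}X\Phi\,\nabla_z\Phi)+\mathcal K=-\eta^{\frac{n+1}{2}}g\,X\Phi
\end{equation}
with
\begin{align*}
A&=\tfrac12a\Phi_\xi^2+b(N+F)-\tfrac12\chi_\xi\Phi^2,\qquad B=\tfrac12b\Phi_\si^2+a(N+F)+\chi\Phi\Phi_\si,\\
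\mathcal K&=-\tfrac12a_\si\Phi_\xi^2-\tfrac12b_\xi\Phi_\si^2-\chi\Phi_\xi\Phi_\si+\Big(\si+\frac{4}{p+1}-2+\nu\Big)a_\xi N+\nu a_\xi F+\tfrac12\chi_{\xi\si}\Phi^2.
\end{align*}
Here $a_\si,b_\xi,\chi_\xi,\chi_\si<0$ and $\chi_{\xi\si}>0$. The coefficient of $N$ is positive because $\si>1$ and $p\le3$. By \eqref{eq:munu}, the quotient of $a_\si b_\xi=\frac\nu\mu(1-\mu)a_\xi^2$ by $\chi^2$ is a constant larger than $1$. Thus
\[
\mathcal K\gtrsim a\big(\si^{-1}\Phi_\xi^2+\xi^{-1}F\big).
\]

Integrate \eqref{eq:id} over $\{\xi\le\xi_1,\ \si\le\si_1\}$. The support of $\Phi$ in this region is compact since $t\le\xi\eta$. On $\{\si=\si_1\}$ we have $A\ge0$. On $\{\xi=\xi_1\}$ we have
\[
\int^{\si_1}B\,d\si\ge\tfrac12\chi\Phi^2\big|_{\si=\si_1}-\tfrac12\int^{\si_1}\chi_\si\Phi^2\,d\si\ge0.
\]
The right hand side of \eqref{eq:id} is supported in $t\le t_0+1$ and contributes $O(\cN^2)$. Letting $\xi_1,\si_1\to\infty$ and using \eqref{eq:box}, we find
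\[
\iint\frac{\xi^\mu}{\si^\nu}\Big(\frac{|(\pa_t-\om_0\cdot\nabla)\varphi|^2}{\eta\si}+\frac{F(\varphi)}{\xi}\Big)dxdt\les\cN^2.
\]
Restrict this integral to $x\cdot\om_0\ge0$, where $t\le\eta\le2t$ and $\frac u2\le\xi\le u$, and integrate in $\om_0$. The integral of $|(\pa_t-\om_0\cdot\nabla)\varphi|^2$ over any hemisphere is comparable to $|\pa\varphi|^2$. This proves \eqref{eq:bulk}, the part $t\le t_0+1$ being bounded by the energy.

The left hand side of \eqref{eq:interior} is nondecreasing in $t$. Since $u\le t\log t$ and
\[
\int_t^{t^2}\frac{dt'}{t'(\log t')^{1+\nu}}\gtrsim(\log t)^{-\nu},
\]
estimate \eqref{eq:interior} follows from \eqref{eq:bulk}.

For \eqref{eq:good} we use the scaling identity, which for our power reads
\[
\frac{d}{dt}\int_{\R^n}tT_{00}+r\,\pa_t\phi\,\pa_r\phi+\frac{n-1}{2}\phi\,\pa_t\phi\,dx=\int_{\R^n}F(\phi)\,dx.
\]
By \eqref{eq:bulk}, the integral of the right hand side up to time $t$ is $O(t^{1-\mu}(\log t)^\nu)=o(t)$. H\"older's inequality on the support gives $\|\phi\|_{L^2}\les t^{1/2}\|\phi\|_{L^{p+1}}\les t^{1/2}$. Finally
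\[
tT_{00}+r\,\pa_t\phi\,\pa_r\phi=\tfrac v2|L\phi|^2+\tfrac u2|\Lb\phi|^2+\tfrac t2|\nabb\phi|^2+tF(\phi),
\]
and $u>0$ on the support. Dividing by $t$ gives \eqref{eq:good}.
\end{proof}

\section{Angular derivatives along almost every direction}
Regard $\psi=r^{\frac{n-1}{2}}\phi$ as a function of $(u,s,\om)$, and let
\[
\cZ_S^*=\{(u,s):\ s\ge S,\ 0\le u\le2s^\theta\}.
\]
For $S\ge10$ the quantities $r$, $t$ and $v=e^s$ are comparable on $\cZ_S^*$. Fix $\beta\in(1,2)$ with $2\beta\theta<1$. The following is the central estimate of the paper.

\begin{Prop}\label{prop:ang}
There are measurable sets $G_S\subset\Sp$, increasing in the integer $S\ge10$, such that $|\Sp\setminus G_S|\les S^{-\theta(\beta-1)}$ and, for every $\ep>0$,
\begin{equation}\label{eq:ang}
\int_{G_S}\iint_{\cZ_S^*}e^{-\ep s}\big(\psi^2+|\Delta_\om\psi|^2\big)\,du\,ds\,d\om\les\cN^2.
\end{equation}
\end{Prop}

We first rescale the half spaces. Given $\om_0\in\Sp$ and $U\ge2$, use the coordinates $(\tau,\si,Y)$ and the notation
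\[
\tau=\frac{4\xi}{U},\qquad Y=\Big(\frac\eta U\Big)^{\frac12}z,\qquad \hat w=(U\eta)^{\frac{n-1}{2}}w.
\]
The derivative in $\si$ at fixed $(\xi,z)$ becomes $D=\pa_\si+\frac12Y\cdot\nabla_Y$. With $\cP=\Delta_Y-4\pa_\tau D$, formula \eqref{eq:box} turns into
\begin{equation}\label{eq:P}
\cP\hat w=(U\eta)^{\frac{n+1}{2}}\Box w,\qquad \ell=U(\tau+|Y|^2),\qquad dxdt=\tfrac12(U\eta)^{\frac{n+1}{2}}d\tau d\si dY.
\end{equation}
We work on the domain
\[
\cD=\{0<\tau<1,\ \tau+|Y|^2<2,\ 0<\si<U^4\}\subset\{\ell<2U\},
\]
whose slices of constant $\tau$ are denoted by $\Sigma_\tau$. Norms on these sets refer to the coordinates $(\tau,\si,Y)$. The domain $\cD$ is the product of a long interval and a fixed convex set, and $\Sigma_\tau$ is the product of the same interval and a ball of radius between $1$ and $\sqrt2$. Hence the constants in their Sobolev and trace inequalities do not depend on $U$ or $\tau$.

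\begin{Lem}\label{lem:energy}
Let $w\in H^1_{\rm loc}(\R^{1+n})$ be supported in $\{t-r\ge4\}$, with $\Box w\in L^2_{\rm loc}$, and let $W=\hat w$. For $\kappa\ge0$ set
\[
\cF(\tau)=\int_{\Sigma_\tau}e^{-\kappa\si}|DW|^2,\qquad \cG(\tau)=\int_{\Sigma_\tau}e^{-\kappa\si}|\nabla_YW|^2.
\]
Then for almost every $\tau_1\in(0,1)$
\begin{equation}\label{eq:EI}
2\cF(\tau_1)+\Big(\frac\kappa2+\frac{3-n}{4}\Big)\int_0^{\tau_1}\cG\,d\tau\le-\int_{\cD\cap\{\tau<\tau_1\}}e^{-\kappa\si}\,DW\,\cP W.
\end{equation}
\end{Lem}

\begin{proof}
By mollifying in $(t,x)$ we may assume that $w$ is smooth. From $\nabla_YD=D\nabla_Y+\frac12\nabla_Y$ and $\dv_YY=n-1$ we get
\[
-DW\,\cP W=2\pa_\tau|DW|^2+\tfrac12\pa_\si|\nabla_YW|^2+\dv_Y\big(\tfrac14Y|\nabla_YW|^2-DW\,\nabla_YW\big)+\tfrac{3-n}{4}|\nabla_YW|^2.
\]
Multiply by $e^{-\kappa\si}$ and integrate over $\cD\cap\{\tau<\tau_1\}$. The function $W$ vanishes near $\tau=0$ and near $\si=0$, and the flux through $\si=U^4$ is nonnegative. On the boundary $\tau+|Y|^2=2$ the outward normal is a positive multiple of $(1,0,2Y)$. So the flux there is a positive multiple of
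\[
2|DW|^2+\tfrac12|Y|^2|\nabla_YW|^2-2\,DW\;Y\cdot\nabla_YW\ge0.\qedhere
\]
\end{proof}

In the next lemma the growth rate $\kappa$ can be taken arbitrarily small, whatever the size of the potential.

\begin{Lem}\label{lem:linear}
Let $\kappa>0$. Let $q=3$ if $n=3$, and $2<q\le3$ if $n=2$. Suppose that $W$ is as in Lemma \ref{lem:energy} and $\cP W=VW+\cR$ on $\cD$. Then
\[
\|e^{-\kappa\si/2}W\|_{L^2_\tau H^1(\Sigma_\tau)}\le C\exp\big(C\|V\|_{L^q(\cD)}^2\big)\,\|e^{-\kappa\si/2}\cR\|_{L^1_\tau L^2(\Sigma_\tau)},
\]
where $C$ depends only on $\kappa$ and $q$.
\end{Lem}

\begin{proof}
Since $W=0$ near $\si=0$, integration by parts gives
\[
\int_0^{U^4}e^{-\kappa\si}W^2d\si\le4\kappa^{-2}\int_0^{U^4}e^{-\kappa\si}|\pa_\si W|^2d\si.
\]
Also $|\pa_\si W|\le|DW|+|\nabla_YW|$ on $\cD$. Hence
\[
\|e^{-\kappa\si/2}W\|_{H^1(\Sigma_\tau)}^2\les\cF+\cG.
\]
As $\Sigma_\tau$ has dimension $n$, the space $H^1(\Sigma_\tau)$ embeds in $L^{2q/(q-2)}$. The right hand side of \eqref{eq:EI} is finite, so $\cF$ is essentially bounded. That right hand side is at most
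\begin{align*}
&\int_0^{\tau_1}\cF^{\frac12}\Big(C\|V\|_{L^q(\Sigma_\tau)}(\cF+\cG)^{\frac12}+\|e^{-\kappa\si/2}\cR\|_{L^2(\Sigma_\tau)}\Big)d\tau\\
&\qquad\le\frac\kappa4\int_0^{\tau_1}\cG\,d\tau+C\int_0^{\tau_1}\big(1+\|V\|_{L^q(\Sigma_\tau)}^2\big)\cF\,d\tau+\|\cF\|_{L^\infty}^{\frac12}\|e^{-\kappa\si/2}\cR\|_{L^1_\tau L^2}.
\end{align*}
Absorb the first term and apply Gronwall's inequality, using $\int_0^1\|V\|_{L^q(\Sigma_\tau)}^2d\tau\le\|V\|_{L^q(\cD)}^2$. This bounds $\|\cF\|_{L^\infty}+\int_0^1\cG\,d\tau$ as required.
\end{proof}

We now estimate the potential for most directions $\om_0$. Let $\Om$ be one of the rotations $x_i\pa_j-x_j\pa_i$. By \eqref{eq:cut} and \eqref{eq:P}, the functions $g_k=(U\eta)^{\frac{n+1}{2}}\Om^kg$ satisfy
\begin{equation}\label{eq:gk}
\cP\hat\varphi=f(\hat\varphi)+g_0,\qquad \|g_k\|_{L^2(\cD)}\les U\cN,\quad k=0,1,2.
\end{equation}

\begin{Lem}\label{lem:directions}
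There is an exponent $q$ as in Lemma \ref{lem:linear} with the following property. For each $U\ge2$ there is a measurable set $\Gamma_U\subset\Sp$ with $|\Sp\setminus\Gamma_U|\les U^{1-\beta}$ such that for $\om_0\in\Gamma_U$
\[
\|f'(\hat\varphi)\|_{L^q(\cD)}\les U^\beta.
\]
If $n=2$, then in addition $\sup_\tau\|\hat\varphi\|_{L^4(\Sigma_\tau)}\les U^4$.
\end{Lem}

\begin{proof}
Fix $(t,x)$ with $r\le t$. We have $\ell=t-r+\frac r2|\om-\om_0|^2$. So the set of $\om_0$ with $\ell<2U$ is empty unless $t-r<2U$, and
\begin{equation}\label{eq:cap}
|\{\om_0:\ \ell<2U\}|\les(U/t)^{\frac{n-1}{2}}.
\end{equation}
Indeed, this is trivial for $t\le4U$, and otherwise $t-r<2U$ implies $r\ge t/2$. Consider
\[
I(\om_0)=\int_\cD F(\hat\varphi)\,d\tau d\si dY=2\iint_\cD(U\eta)^{\frac{n-1}{2}}F(\varphi)\,dxdt.
\]
Since $\eta\le2t$, estimates \eqref{eq:cap} and \eqref{eq:flux} give $\int I\,d\om_0\les U^n$. Hence $I\le U^{n+\beta-1}$ outside a set of measure $\les U^{1-\beta}$, and for these directions
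\begin{equation}\label{eq:Ln}
\|f'(\hat\varphi)\|_{L^n(\cD)}\les I^{\frac1n}\le U^{1+\frac{\beta-1}{n}}.
\end{equation}
This proves the lemma for $n=3$.

Let $n=2$. On $\cD\cap\operatorname{supp}\varphi$ we have $t=\frac12(\eta+\ell)\le U\eta\le Ue^{U^4}$. Using $\pa_\tau=\frac U2(\pa_t-\om_0\cdot\nabla)$, then \eqref{eq:cap} and energy conservation, we obtain
\[
\int\|\pa_\tau\hat\varphi\|_{L^2(\cD)}^2d\om_0\les U^2\int\!\iint_\cD t^{-\frac12}|\pa\varphi|^2dxdt\,d\om_0\les U^{\frac52}\int_1^{Ue^{U^4}}\frac{dt}{t}\les U^7.
\]
After removing a further set of measure $\les U^{-1}$ we have $\|\pa_\tau\hat\varphi\|_{L^2(\cD)}\le U^4$.

Next apply \eqref{eq:EI} to $W=\hat\varphi$ with $\kappa=0$. In the identity
\[
f(\hat\varphi)D\hat\varphi=\pa_\si F(\hat\varphi)+\tfrac12\pa_Y\big(YF(\hat\varphi)\big)-\tfrac12F(\hat\varphi)
\]
the first two terms have nonnegative outward flux. By \eqref{eq:gk}, the right hand side of \eqref{eq:EI} is therefore at most $\frac12I+CU\|\cF\|_{L^\infty}^{1/2}$. Since $I\le U^3$, it follows that
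\[
\|D\hat\varphi\|_{L^2(\cD)}^2+\|\pa_Y\hat\varphi\|_{L^2(\cD)}^2\les U^3.
\]
Moreover $\|\hat\varphi\|_{L^2(\cD)}^2\les|\cD|^{1/2}I^{1/2}\les U^4$. Altogether $\|\hat\varphi\|_{H^1(\cD)}\les U^4$.

The domain $\cD$ is three dimensional. The trace theorem gives the bound in $L^4(\Sigma_\tau)$, and Sobolev's inequality gives $\|f'(\hat\varphi)\|_{L^3(\cD)}\les U^8$. The exponent $1+\frac{\beta-1}{2}$ in \eqref{eq:Ln} is smaller than $\beta$, so interpolation gives the claim for a fixed $q>2$ close to $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ang}]
Let $\om_0\in\Gamma_U$ and $W_k=(U\eta)^{\frac{n-1}{2}}\Om^k\varphi$ for $k=0,1,2$. The function $f'$ is locally Lipschitz and $\Om$ commutes with $\Box$. By homogeneity,
\begin{gather*}
\cP W_0=p^{-1}f'(\hat\varphi)W_0+g_0,\qquad \cP W_1=f'(\hat\varphi)W_1+g_1,\\
\cP W_2=f'(\hat\varphi)W_2+f''(\hat\varphi)W_1^2+g_2.
\end{gather*}
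We claim that for every $\kappa>0$
\begin{equation}\label{eq:Wk}
\|e^{-\kappa\si/2}W_k\|_{L^2_\tau H^1(\Sigma_\tau)}\le\exp(C_\kappa U^{2\beta})\,\cN,\qquad k=0,1,2.
\end{equation}
For $k=0,1$ this follows from Lemmas \ref{lem:linear} and \ref{lem:directions} and from \eqref{eq:gk}. For $k=2$ we must also bound the quadratic term. If $n=3$, use $|f''|\le2$ and $H^1(\Sigma_\tau)\subset L^4$. If $n=2$, use $\|f''(\hat\varphi)\|_{L^4(\Sigma_\tau)}\les U^4$ and $H^1(\Sigma_\tau)\subset L^8$. In both cases
\[
\|e^{-\kappa\si/2}f''(\hat\varphi)W_1^2\|_{L^1_\tau L^2}\les U^4\|e^{-\kappa\si/4}W_1\|_{L^2_\tau H^1}^2.
\]
The right hand side is controlled by the case $k=1$ with $\kappa/2$ in place of $\kappa$. Thus Lemma \ref{lem:linear} gives \eqref{eq:Wk} for $k=2$.

For an integer $j\ge10$, let $U_j$ be the power of two with $8(j+1)^\theta\le U_j<16(j+1)^\theta$. Put $G_S=\bigcap_{j\ge S}\Gamma_{U_j}$. Summation over the distinct values of $U_j$ gives the bound for $|\Sp\setminus G_S|$.

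Fix $j\ge S$ and let $Q_j=\cZ_S^*\cap\{j\le s\le j+1\}$. By taking a maximal separated subset, cover $G_S$ by $O(e^{j(n-1)/2})$ caps $\{|\om-\om_0|\le e^{-j/2}\}$ with centers $\om_0\in G_S$. If $(u,s)\in Q_j$ and $\om$ is in such a cap, then
\[
\ell=2u+\tfrac r2|\om-\om_0|^2\le4(j+1)^\theta+2<U_j,\qquad j\le\si\le j+2<U_j^4,
\]
where the last inequality uses $\theta>\frac14$. So every such point of the support lies in the domain $\cD$ associated with $\om_0$ and $U_j$.

By \eqref{eq:P} and \eqref{eq:Wk}, the integral of $|\Om^k\phi|^2dxdt$ over these points is
\[
\les e^{j(\kappa+\frac{3-n}{2})}\exp(C_\kappa U_j^{2\beta})\,\cN^2,
\]
with a larger $C_\kappa$. Now sum over the caps, and use $dxdt=2vr^{n-1}du\,ds\,d\om$ and $\Delta_\om=\sum_\Om\Om^2$. This yields
\[
\int_{G_S}\iint_{Q_j}\psi^2+|\Delta_\om\psi|^2\,du\,ds\,d\om\les\exp\big(\kappa j+C'_\kappa j^{2\beta\theta}\big)\cN^2.
\]
Take $\kappa=\ep/2$. Since $2\beta\theta<1$, multiplying by $e^{-\ep j}$ and summing in $j$ proves \eqref{eq:ang}.
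\end{proof}

\section{The asymptotic profile of the solution}
In the variables $(u,s,\om)$, equation \eqref{eq:NLW} reads
\begin{equation}\label{eq:ray}
\psi_{us}+\frac vrf(\psi)=H,\qquad H=\frac{v}{r^2}\Big(\Delta_\om+\frac{(n-1)(3-n)}{4}\Big)\psi.
\end{equation}
For almost every $\om$, the function $\psi(\cdot,\cdot,\om)$ is in $C^1\cap H^2_{\rm loc}$ and satisfies \eqref{eq:ray} almost everywhere. We begin with the energy in a single direction,
\[
m(s,\om)=\frac12\int_0^{s^\theta}\psi_u^2\,du.
\]

\begin{Lem}\label{lem:ray}
For almost every $\om$, $m(s,\om)$ has a finite limit $m_\infty(\om)$ as $s\to\infty$. For every integer $S\ge10$,
\begin{equation}\label{eq:lower}
\int_{G_S}m(S,\om)\,d\om\le\int_{\Sp}m_\infty\,d\om+CS^{-\delta}\cN^2,
\end{equation}
where $C$ depends only on $R$, $M$ and $\theta$.
\end{Lem}

\begin{proof}
On $\cZ_S^*$ we have $\psi_u^2\les r^{n-1}|\pa\phi|^2+e^{-2s}\psi^2$ and $F(\psi)=r^nF(\phi)$. Hence \eqref{eq:bulk} and \eqref{eq:ang} give
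\begin{equation}\label{eq:bulkray}
\int_{G_S}\iint_{\cZ_S^*}u^\mu s^{-\nu}\big(s^{-1}\psi_u^2+u^{-1}F(\psi)\big)\,du\,ds\,d\om\les\cN^2.
\end{equation}
Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $k=1,2$ put
\[
\zeta_k=\zeta(kus^{-\theta}),\qquad m_k=\frac12\int\zeta_k\psi_u^2\,du.
\]
Then $m_2\le m\le m_1$. Multiplying \eqref{eq:ray} by $\zeta_k\psi_u$, we find
\[
\pa_sm_k=\int\tfrac12(\pa_s\zeta_k)\psi_u^2+\pa_u\Big(\frac vr\zeta_k\Big)F(\psi)+\zeta_k\psi_uH\,du.
\]
Therefore $|\pa_sm_1|+|\pa_sm_2|+s^{-1}(m_1-m_2)$ is at most a constant times
\[
\int_{s^\theta/2}^{2s^\theta}s^{-1}\psi_u^2+u^{-1}F(\psi)\,du+e^{-s}\int_2^{2s^\theta}\psi_u^2+F(\psi)+\psi^2+|\Delta_\om\psi|^2\,du.
\]
In the first integral $u^\mu s^{-\nu}\gtrsim s^\delta$. By \eqref{eq:bulkray} and \eqref{eq:ang},
\[
\int_{G_S}\int_S^\infty|\pa_sm_1|+|\pa_sm_2|+\frac{m_1-m_2}{s}\,ds\,d\om\les S^{-\delta}\cN^2.
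\]
So for almost every $\om\in G_S$ both $m_1$ and $m_2$ converge, and their limits are equal. The same bound gives \eqref{eq:lower}. Finally, $\bigcup_SG_S$ has full measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For almost every $\om$ there is an $S$ such that $m(\cdot,\om)$ is bounded on $[S,\infty)$ and the inner integral in \eqref{eq:ang} is finite for all $\ep>0$. Fix such an $\om$. In this proof constants may depend on it.

By the Cauchy--Schwarz inequality, $\psi^2\le2um\le Cu$ on $\cZ_S$. As $p\le3$, there is $K\ge1$ such that
\begin{equation}\label{eq:Lip}
|f'(y)|\le K(1+u)\qquad\text{whenever }|y|\le|\psi(u,s)|+1,\quad (u,s)\in\cZ_S.
\end{equation}
By \eqref{eq:ray}, the error $\cR=\psi_{us}+f(\psi)=H-\frac urf(\psi)$ satisfies
\begin{equation}\label{eq:R}
e^{\lambda s}\cR\in L^2(\cZ_S)\qquad\text{for every }\lambda<1.
\end{equation}

\emph{Existence.} If $(u,s)\in\cZ_S$, then $[0,u]\times[s,\infty)\subset\cZ_S$. We may thus define
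\[
\cI[w](u,s)=\int_0^u\int_s^\infty w(u',s')\,ds'du',\qquad \|h\|_\lambda=\sup_{\cZ_S}e^{\lambda s-2K(1+u)^2}|h|.
\]
Since $\pa_u\pa_s\cI[w]=-w$, the function $\Psi=\psi+h$ solves \eqref{eq:1D} provided that
\begin{equation}\label{eq:fix}
h=\cI\big[f(\psi+h)-f(\psi)+\cR\big].
\end{equation}
For $\frac12\le\lambda<1$, direct integration and \eqref{eq:R} give
\begin{equation}\label{eq:contr}
\big\|\cI[K(1+u)|h|]\big\|_\lambda\le\frac{1}{4\lambda}\|h\|_\lambda\le\frac12\|h\|_\lambda,\qquad \|\cI[\cR]\|_\lambda\le C_\lambda.
\end{equation}
These bounds persist when $S$ is increased. On $\cZ_S$ we have $(1+u)^2\le4s^{2\theta}$, and $2\theta<1$. So we can increase $S$ until $\|h\|_{1/2}\le2C_{1/2}$ implies $|h|\le1$.

By \eqref{eq:Lip} and \eqref{eq:contr}, the right hand side of \eqref{eq:fix} is then a contraction of the ball $\{\|h\|_{1/2}\le2C_{1/2}\}$ of continuous functions. The iterates starting from $0$ vanish for $u\le2$ and satisfy $\|h\|_\lambda\le2C_\lambda$ for every $\lambda\in[\frac12,1)$. The fixed point inherits both properties. Hence $|h|\le C_\ep e^{-(1-\ep)s}$ on $\cZ_S$, which is \eqref{eq:main}.

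For later use, note that the whole integrand in \eqref{eq:fix} satisfies \eqref{eq:R}. Differentiating in $u$ and applying the Cauchy--Schwarz inequality in $s'$, we get
\begin{equation}\label{eq:hu}
|\Psi_u-\psi_u|(u,s)\le e^{-s/2}k(u)\quad\text{on }\cZ_S,\qquad\text{for some }k\in L^2(0,\infty).
\end{equation}

\emph{Uniqueness.} Let $\tilde\Psi$ be a profile with $\tilde\Psi-\psi=O(e^{-\lambda s})$ on $\{u\le U\}$, for some $\lambda>0$. On the part of the common domain where $u\le U$, both $\Psi$ and $\tilde\Psi$ are bounded. Their difference $d$ therefore satisfies $|d|\le K'\cI[|d|]$ for some $K'$. It follows that the finite quantity $\sup e^{\lambda s-2K'u/\lambda}|d|$ is at most half of itself, so $d=0$ there. This proves uniqueness. The choice $\tilde\Psi=0$ proves the last assertion of the first remark in the introduction.

\emph{Proof of \eqref{eq:log}.} By \eqref{eq:1D}, $\Psi_u$ is absolutely continuous in $s$ and $\Psi_s$ is absolutely continuous in $u$, and
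\[
\pa_s\Big(\frac{\Psi_u^2}{2u}+\frac{sF(\Psi)}{u^2}\Big)+\pa_u\Big(\frac{s\Psi_s^2}{2u^2}+\frac{F(\Psi)}{u}\Big)=-\frac{s\Psi_s^2}{u^3}\le0.
\]
Integrate over $[1,U]\times[s_1,s]$, where $U\ge2$ and $s_1=\max(S,U^{1/\theta})$. This gives $\int_0^U\Psi_u^2+sF(\Psi)\,du\le C_U$. Consequently
\[
\sup_{u\le U}|\Psi|^{\frac{p+3}{2}}\le C\Big(\int_0^U\Psi_u^2\,du\Big)^{\frac12}\Big(\int_0^UF(\Psi)\,du\Big)^{\frac12}\le C_U\,s^{-\frac12}.
\]
Together with \eqref{eq:main} and the local boundedness of $\phi$, this proves \eqref{eq:log}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Part (i) follows from \eqref{eq:interior} and \eqref{eq:munu}, since $s\ge\log\frac t2\ge\frac12\log t$.

Let $\bV_0=\frac12r^{-\frac{n-1}{2}}\psi_u\,(1,-\om)$ for $0\le u\le s^\theta$, and $\bV_0=0$ otherwise. By (i) and \eqref{eq:good},
\begin{equation}\label{eq:V0}
\|\pa\phi-\bV_0\|_{L^2(\R^n)}\to0,\qquad \tfrac12\|\bV_0\|_{L^2(\R^n)}^2\to E\qquad\text{as }t\to\infty.
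\end{equation}
By Lemma \ref{lem:ray} and \eqref{eq:hu}, the limit $\cE(\om)$ exists and equals $m_\infty(\om)$ for almost every $\om$.

Write $\|\cdot\|_\om$ for the norm of $L^2(r^{n-1}dr)$ on the ray of direction $\om$ at time $t$. For large $t$ this ray meets the wave zone in the curve
\[
s=\log(t-u),\qquad 0\le u\le s_t^\theta,
\]
where $s_t$ is the value of $s$ at the inner end point. On this curve $|dr|=2|du|$ and $0\le s-s_t\les t^{-1}\log t$. By \eqref{eq:1D}, replacing $\Psi_u(u,s)$ with $\Psi_u(u,s_t)$ causes an error $O(t^{-1/2})$. In view of \eqref{eq:hu} we conclude that for almost every $\om$
\begin{equation}\label{eq:rayconv}
X_t(\om):=\|\bV_0-\bV\|_\om\to0,\qquad \tfrac12\|\bV\|_\om^2\to\cE(\om).
\end{equation}
Fatou's lemma and \eqref{eq:V0} now give $\int\cE\,d\om\le E$.

Increasing $S(\om)$ can only decrease $\|\bV\|_\om$, and $\|\bV\|_\om=0$ for $t<e^{S(\om)}$. So we may arrange that
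\[
\tfrac12\|\bV\|_\om^2\le\cE(\om)+1\qquad\text{for all }t.
\]
At each step we take $K$ and $S(\om)$ to be the least admissible integers. Then $\bV$ is measurable, because $\Psi_\om$ is the limit of the iteration \eqref{eq:fix}.

For large $t$ the functions $X_t$ are bounded in $L^2(\Sp)$, and they tend to zero almost everywhere. Hence they tend to zero in $L^\alpha$ for $\alpha<2$ and weakly in $L^2$. By Egorov's theorem they also tend to zero uniformly outside sets of arbitrarily small measure (the continuous parameter is harmless, as $X_t(\om)$ is continuous in $t$). With \eqref{eq:V0} this proves (ii).

By dominated convergence $\frac12\|\bV\|_{L^2}^2\to\int\cE\,d\om$. By the weak convergence of $X_t$,
\[
\Big|\int_{\R^n}(\bV_0-\bV)\cdot\bV\,dx\Big|\le\int_{\Sp}X_t\sqrt{2\cE+2}\,d\om\to0.
\]
Expanding $\|\bV_0\|_{L^2}^2=\|(\bV_0-\bV)+\bV\|_{L^2}^2$ and using \eqref{eq:V0} proves (iii).

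For radial data $\|\bV_0\|_\om$ does not depend on $\om$. Then \eqref{eq:V0} and \eqref{eq:rayconv} give $|\Sp|\,\cE=E$, that is, $E_{\rm def}=0$.

We treat the other two claims of (iv) together. Let $\phi^j$ be the sequence of solutions in question. In the first case let $\lambda_j=1$ and let $\phi^*$ be the limiting radial solution. In the second case let $\lambda_j\to0$ be the amplitudes and let $\phi^*$ be the free wave with data $(\phi_0,\phi_1)$. Denote by $E^*$ the conserved energy of $\phi^*$.

On bounded time intervals, $\phi^j/\lambda_j$ converges to $\phi^*$ in the energy norm and is bounded in $H^3\times H^2$. So it converges in $C^1$. Moreover $E^j/\lambda_j^2\to E^*$. The constants in Proposition \ref{prop:ang} and in \eqref{eq:lower} are uniform in $j$. Hence for every $S$
\[
\liminf_{j\to\infty}\lambda_j^{-2}\int_{\Sp}\cE^j\,d\om\ge\inf_G\int_Gm^*(S,\om)\,d\om-CS^{-\delta},
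\]
where the infimum is over all $G$ with $|\Sp\setminus G|\le CS^{-\theta(\beta-1)}$.

As $S\to\infty$, the lower limit of the right hand side is at least $E^*$. In the radial case this holds because $m^*(S,\om)$ is independent of $\om$ and tends to $E^*/|\Sp|$. In the free case it follows from the classical theory of the radiation field (see \cite{Friedlander} and \cite[Section 6.2]{Hormander}): for $C_c^\infty$ data, $\psi_u^*$ converges locally uniformly in $(u,\om)$ as $s\to\infty$, and the limit has squared $L^2(du\,d\om)$ norm $2E^*$. Therefore $E_{\rm def}^j=o(\lambda_j^2)$, which completes the proof.
\end{proof}

\end{document}
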